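\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\operatorname*{\mathbb{E}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fc}{fc}
\DeclareMathOperator{\psdrk}{rk_{psd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Subexponential semidefinite programs do not beat $k/4$\\
for $k$-dimensional matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

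\begin{document}
\maketitle

\begin{abstract}
Hajiaghayi and Mittal recently gave a polynomial-size linear program for
$k$-dimensional matching with integrality gap $k/4+O(\sqrt k)$, and showed
that no polynomial-time algorithm improves the constant $1/4$ unless
$\mathrm{NP}\subseteq\mathrm{BPP}$. We prove an unconditional and
exponential lower bound for relaxations: for fixed $\eps>0$ and every
sufficiently large fixed $k$, every linear or semidefinite program with gap
at most $(1-\eps)k/4$ has size $2^{\Omega(n)}$, where $n$ is the number of
vertices in each part. The exponent has the optimal order, since an exact
linear program of size $2^{O(n)}$ exists. Thus the size of the best
relaxation jumps from polynomial to $2^{\Theta(n)}$ at gap $(1/4+o(1))k$.
For every $k\ge3$ we also show that a gap of $1+\delta$ requires size
$2^{\Omega(n)}$, for an absolute constant $\delta>0$.

The hard instances come from systems of difference constraints, each of
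which holds only modulo a line. These systems are almost as unsatisfiable as
a bounded-degree system can be, but linearly many levels of the
sum-of-squares hierarchy consider them satisfiable. We transfer this to all
semidefinite programs by tensorizing a matrix inequality for a single
variable.
\end{abstract}

\section{Introduction}

In $k$-dimensional matching we are given a $k$-partite $k$-uniform hypergraph
and look for a largest collection of disjoint hyperedges. It is a special
case of $k$-set packing and of $k$-matroid intersection, and it is a standard
test for the strength of convex relaxations. The natural linear program has
an integrality gap of about $k$, and adding variables and constraints lowers
the gap by a constant factor. One would like to know where this process ends.

The computational version of the question was answered very recently. The
best polynomial-time approximation ratio is $(1/4+o(1))k$ unless
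$\mathrm{NP}\subseteq\mathrm{BPP}$, and it is attained by rounding a linear
program \cite{HM,HMWZC}. This leaves two questions about relaxations:
(1) whether the constant $1/4$ can be shown to be optimal for all small
linear and semidefinite programs without a complexity assumption, and
(2) whether programs of quasi-polynomial or subexponential size do better.

We settle both. Theorem~\ref{thm:main} shows that improving the constant
$1/4$ requires semidefinite programs of size $2^{\Omega(n)}$. Up to the
constant in the exponent, this is the cost of solving the problem exactly.
The theorem makes no assumption on the symmetry of the program, on the size
of its coefficients, or on the time needed to construct it.

\subsection{History of relaxations for hypergraph matching}

F\"uredi, Kahn and Seymour \cite{FKS} proved that the natural linear program
for weighted $k$-set packing has gap at most $k-1+1/k$. Chan and Lau
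\cite{CL} showed that a gap of $k-2$ survives linearly many rounds of the
Sherali--Adams hierarchy. They also showed that a different polynomial-size
linear program has gap at most $(k+1)/2$ for unit weights. Hence a lower
bound against one hierarchy says little about relaxations in general.

Hajiaghayi and Mittal \cite{HM} lowered the gap to $k/4+O(\sqrt k)$ for unit
weights. They and Hu, Ma, Wu, Zhang and Chen \cite{HMWZC} obtained ratio
$(1/4+o(1))k$ for arbitrary weights, together with matching hardness under
randomized reductions. Earlier hardness factors were $k/12$ \cite{LST} and
$k/8$ \cite{MZ}, up to lower-order terms. The optimality of the constant
$1/4$ for the relaxation in \cite{HM} is deduced there from NP-hardness. The
unconditional lower bound in that paper concerns matroids given by oracles
and does not apply to hypergraph matching.

Lower bounds against all formulations go back to Yannakakis \cite{Yan}.
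Rothvo\ss{} \cite{Rot} proved an exponential lower bound for linear programs
describing matchings in graphs exactly, and an exponential bound for
semidefinite programs appeared in \cite{OAI}. For graphs, however, the
odd-set inequalities of bounded size give gap $1+\delta$ in polynomial size
for every fixed $\delta>0$; see \cite{Sin} for the trade-off. For constraint
satisfaction problems, lower bounds against hierarchies have been lifted to
all linear programs \cite{CLRS,KMR} and to all semidefinite programs
\cite{LRS}. Kothari and Lin \cite{KL} recently obtained exponential
semidefinite lower bounds in that setting.

\subsection{Related work}

We use the model of Braun, Pokutta and Zink \cite{BPZ}. The passage from
binary constraint systems of degree $d$ to matchings in about $2d$ dimensions
is due to Hajiaghayi and Mittal \cite{HM}. In particular,
Lemma~\ref{lem:cover} is a version of their Lemma~8.7, for which we give a
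proof. Bounding the value of a sparse system by a union bound over
assignments also follows \cite{HM,LM}.

Our pseudo-expectation is built by the method of Grigoriev \cite{Gri} and
Schoenebeck \cite{Sch}. Its analysis exploits long induced paths in locally
sparse graphs, an idea used for linear hierarchies in \cite{ABLT,CMM}.

Lifting a pseudo-expectation through a pointer gadget is the strategy of Lee,
Raghavendra and Steurer \cite{LRS}. The gadgets in \cite{CLRS,KMR,LRS} grow
with the number of variables. They cannot be used with the reduction of
\cite{HM}, which accommodates only a number of labels bounded in terms of
$k$. We therefore prove a lifting theorem with bounded gadgets,
Theorem~\ref{thm:lift}, with the explicit dependence on the parameters that
we need. In view of \cite{KL}, we claim no priority for exponential
semidefinite lifting as such.

\subsection{Contribution}

\begin{enumerate}
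\item \textbf{A sharp threshold for all linear and semidefinite programs.}
Gap $(1-\eps)k/4$ requires size $2^{\Theta(n)}$ (Theorem~\ref{thm:main}),
whereas gap $k/4+O(\sqrt k)$ is attained by a polynomial-size linear program.
The lower bound holds for $0/1$ weights. It therefore applies also to
weighted $k$-dimensional matching and to $k$-set packing.

\item \textbf{No approximation scheme from dimension three on.}
In contrast to matchings in graphs, a gap of $1+\delta$ requires exponential
size for every $k\ge3$ (Theorem~\ref{thm:three}).

\item \textbf{An optimal gap for binary constraints at linear level.}
We construct $d$-regular systems in which only a $(2+o(1))/d$ fraction of the
constraints can be satisfied simultaneously, while a pseudo-expectation of
linear level satisfies all of them (Proposition~\ref{prop:csp}). The
fraction cannot be improved asymptotically for systems of this kind, since
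the constraints on a spanning tree can always be satisfied.
\end{enumerate}

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation, describes the model and proves the
lifting theorem. Section~\ref{sec:main} states the main results and derives
them from a family of hard instances. That family is reduced to a constraint
system in Section~\ref{sec:reduction}, and the system is constructed and
analyzed in Sections~\ref{sec:system} and~\ref{sec:pseudo}.

\section{Preliminaries}\label{sec:prelim}

We write $[B]=\{1,\dots,B\}$. Expectations $\Ex$ are taken over uniform
distributions. The cone of real symmetric positive semidefinite $r\times r$
matrices is $\Sym^r_+$, and $\norm{\cdot}$ is the Frobenius norm. We often
use that $\tr(AA')\ge0$ and $\norm A\le\tr A$ for $A,A'\in\Sym^r_+$. A
hypergraph is identified with its set of hyperedges, and $\nu(H)$ is the
largest size of a matching in $H$.

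\subsection{Characters and pseudo-expectations}

Let $Z$ be a finite group isomorphic to $\F_2^\ell$ for some $\ell$, and let
$V$ be a finite set. The characters $\chi_\alpha$ of $Z^V$ take values
$\pm1$, satisfy $\chi_\alpha\chi_{\alpha'}=\chi_{\alpha+\alpha'}$, and form
an orthonormal basis of the real functions on $Z^V$. We write $|\alpha|$ for
the number of coordinates $v\in V$ on which $\chi_\alpha$ depends.

\begin{definition}[Pseudo-expectation]
A \emph{pseudo-expectation of level $D$} is a linear functional $\pE$ on the
real functions on $Z^V$ such that $\pE\,1=1$, $|\pE\chi_\alpha|\le1$ for all
$\alpha$, and the matrix
$(\pE\chi_{\alpha+\alpha'})_{|\alpha|,|\alpha'|\le D}$ is positive
semidefinite.
\end{definition}

\subsection{Approximations via semidefinite programs}

Let $\mathcal K_{k,n}$ be the complete $k$-partite $k$-uniform hypergraph with
$n$ vertices in each part. The instances of $k$-dimensional matching are the
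subhypergraphs $H\subseteq\mathcal K_{k,n}$. A formulation is a single convex
set that serves all instances, with the instance entering through the
objective function.

\begin{definition}[Formulation]
A \emph{semidefinite formulation of size $r$ and gap $\rho$} consists of the
intersection $\mathcal Q$ of $\Sym^r_+$ with an affine subspace, a point
$X^M\in\mathcal Q$ for every matching $M$ of $\mathcal K_{k,n}$, and an affine
function $w^H$ for every $H\subseteq\mathcal K_{k,n}$, such that
\[
 w^H(X^M)=|M\cap H|
 \qquad\text{and}\qquad
 \sup_{X\in\mathcal Q}w^H(X)\le\rho\,\nu(H)
\]
for all $M$ and $H$. The least size of such a formulation is
$\fc(k,n,\rho)$.
\end{definition}

A linear program with $r$ inequalities is the special case of diagonal
matrices, obtained by placing the slacks of the inequalities on the diagonal.

\begin{example}[An exact formulation]\label{ex:exact}
Form an acyclic digraph on the $2^{kn}$ vertex subsets of $\mathcal K_{k,n}$
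and a sink. It has an arc from $U$ to $U\cup h$ for every hyperedge $h$
disjoint from $U$, and an arc from every $U$ to the sink. Paths from
$\emptyset$ to the sink correspond to ordered matchings. The polytope of unit
flows is therefore a formulation with gap $1$ and size $2^{kn}(n^k+1)$ at
most.
\end{example}

\begin{example}[The neighborhood relaxation]\label{ex:HM}
Take a variable $u_h$ for each hyperedge $h$ of a hypergraph $H$. For every
matching $M_0$ of at most $\beta$ hyperedges, require that the restriction of
$u$ to the hyperedges meeting $M_0$ is a convex combination of matchings. For
fixed $k$ and $\beta$ this is a linear program of polynomial size. By
\cite[Corollary~4.5]{HM}, there is a $\beta$ depending only on $k$ for which
every feasible $u$ satisfies $\sum_h u_h\le(k/4+O(\sqrt k))\,\nu(H)$. A
feasible solution for $\mathcal K_{k,n}$ restricts to a feasible solution for
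every subhypergraph. Hence the program for $\mathcal K_{k,n}$ is a
polynomial-size formulation with gap $k/4+O(\sqrt k)$.
\end{example}

The \emph{positive semidefinite rank} $\psdrk S$ of a nonnegative matrix $S$
is the least $r$ for which $S(x,y)=\tr(A_xP_y)$ with $A_x,P_y\in\Sym^r_+$. We
need one direction of the factorization theorem \cite{GPT,BPZ}.

\begin{lemma}[Factorization]\label{lem:fact}
Let $M_x$ be matchings and $H_y$ subhypergraphs of $\mathcal K_{k,n}$, and let
$\rho\ge1$. If $\tau\ge\rho\,\nu(H_y)$ for all $y$, then
\[
 \psdrk\bigl(\tau-|M_x\cap H_y|\bigr)_{x,y}\le\fc(k,n,\rho)+1 .
\]
\end{lemma}

\begin{proof}
Take a formulation of least size. After passing to the smallest face of the
cone that contains $\mathcal Q$, which is a semidefinite cone of no larger
order, we may assume that $\mathcal Q$ contains a positive definite matrix.
Strong duality then gives $Y_y\succeq0$ and $\mu_y\ge0$ with
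$\tau-w^{H_y}(X)=\tr(XY_y)+\mu_y$ on $\mathcal Q$. Put
$A_x=X^{M_x}\oplus(1)$ and $P_y=Y_y\oplus(\mu_y)$.
\end{proof}

\subsection{Lower bounds on the semidefinite rank via pseudo-expectations}

Fix an integer $B\ge1$. A \emph{pointer} is a vector $x\in[B]^V$. A
\emph{table} is a family $y=(y_v)_{v\in V}$ of maps $y_v\colon[B]\to Z$.
Together they select the assignment $y[x]=(y_v(x_v))_{v\in V}\in Z^V$.

\begin{theorem}[Lifting]\label{thm:lift}
Let $\varphi\colon Z^V\to\R_{\ge0}$, and let $\pE$ be a pseudo-expectation of
level $D\ge1$ with $\pE\varphi<0$. If $B\ge(17\,|Z|\,|V|/D)^2$, then
\[
 \psdrk\bigl(\varphi(y[x])\bigr)_{x,y}
 \ \ge\ 2^{D-2}\,\frac{-\pE\varphi}{\max\varphi}.
\]
\end{theorem}

Put $\lambda=B^{1/4}$. For $z\in Z^V$ let $W(z)$ be the row of blocks
$\lambda^{-|\alpha|}\chi_\alpha(z)I_r$, one for each character. The following
lemma writes conditional averages of a matrix-valued function as squares
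whose high-degree terms are exponentially small.

\begin{lemma}\label{lem:gram}
Let $P$ assign a matrix $P_y\in\Sym^r_+$ to every table $y$. Then there are
positive semidefinite matrices $G_x$ of order $r|Z|^{|V|}$, one for each
pointer $x$, such that
\begin{align}
 \Ex\bigl[P_y\bigm| y[x]=z\bigr]&=W(z)\,G_x\,W(z)^{\mathsf T}
   \qquad\text{for all $x$ and $z$},\label{eq:gram}\\
 \Ex_x\norm{G_x}^2&\le\Ex_y\norm{P_y}^2.\label{eq:norm}
\end{align}
\end{lemma}

\begin{proof}
\emph{One variable.} Let $|V|=1$, so that $x\in[B]$ and $y\in Z^B$. Write
$\bar P=\Ex P_y$ and $P^x(z)=\Ex[P_y\mid y(x)=z]$. The functions
$y\mapsto P^x(y(x))-\bar P$ and the constant $\bar P$ are the projections of
$P$ onto mutually orthogonal subspaces. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
 \norm{\bar P}^2+\sum_{x\in[B]}\Ex_z\norm{P^x(z)-\bar P}^2
 \le\Ex_y\norm{P_y}^2 .
\end{equation}
Fix $x$ and expand the positive semidefinite square root
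$T(z)=P^x(z)^{1/2}$ as $\sum_\alpha T_\alpha\chi_\alpha(z)$. The matrices
$T_\alpha$ are symmetric. Let $L$ be the column of blocks
$\lambda^{|\alpha|}T_\alpha$ and put $G_x=LL^{\mathsf T}$. Since
$W(z)L=T(z)$, equation~\eqref{eq:gram} holds.

By Parseval's identity, $\sum_\alpha T_\alpha^2=\Ex_zT(z)^2=\bar P$. Put
$\Delta=\sum_{\alpha\ne0}T_\alpha^2$. Then $0\preceq\Delta\preceq\bar P$, so
$\tr\Delta^2\le\tr(\bar P\Delta)$, and
\begin{equation}\label{eq:Gx}
 \norm{G_x}^2=\norm{L^{\mathsf T}L}^2
 =\norm{\bar P+(\lambda^2-1)\Delta}^2
 \le\norm{\bar P}^2+(\lambda^4-1)\tr(\bar P\Delta).
\end{equation}
To bound the last term, let $K=\bar P^{1/2}$ and $U(z)=T(z)-K$. We have
$\Ex_zU(z)^2=\Delta+(T_0-K)^2\succeq\Delta$, and therefore
$\tr(\bar P\Delta)\le\Ex_z\norm{U(z)K}^2$. Moreover
$P^x(z)-\bar P=TU+UK$, where $T=T(z)$ and $U=U(z)$. Since $UTU\succeq0$ and
$K\succeq0$,
\[
 \norm{TU+UK}^2=\norm{TU}^2+\norm{UK}^2+2\tr(UTU\,K)\ge\norm{UK}^2 .
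\]
Thus $\tr(\bar P\Delta)\le\Ex_z\norm{P^x(z)-\bar P}^2$. Substitute this in
\eqref{eq:Gx} and average over $x$. As $\lambda^4-1<B$,
inequality~\eqref{eq:bessel} yields \eqref{eq:norm}.

\emph{Several variables.} We use induction on $|V|$. Split off one coordinate
and write $x=(x_1,x')$, $y=(y_1,y')$ and $z=(z_1,z')$. For each fixed $y'$,
apply the one-variable case to $y_1\mapsto P_{(y_1,y')}$. This gives positive
semidefinite matrices $G_{x_1}(y')$. For each fixed $x_1$, apply the
induction hypothesis to $y'\mapsto G_{x_1}(y')$, and call the resulting
matrices $G_x$. The two norm bounds combine to \eqref{eq:norm}. Since $y_1$
and $y'$ are independent,
\[
 \Ex\bigl[P_y\bigm|y[x]=z\bigr]
 =W(z_1)\,\Ex\bigl[G_{x_1}(y')\bigm|y'[x']=z'\bigr]\,W(z_1)^{\mathsf T}
 =W(z_1)W(z')\,G_x\,W(z')^{\mathsf T}W(z_1)^{\mathsf T},
\]
where the blocks of $W(z')$ have order $r|Z|$. Finally, $W(z_1)W(z')=W(z)$
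when the blocks are ordered accordingly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $\varphi(y[x])=\tr(A_xP_y)$ with $A_x,P_y\in\Sym^r_+$, and write
$\mu=\max\varphi$. All $A_x$ are supported on the range of
$\bar A=\Ex_xA_x$. Restrict to this range, which does not increase $r$. Then
replace $A_x$ by $\bar A^{-1/2}A_x\bar A^{-1/2}$ and $P_y$ by
$\bar A^{1/2}P_y\bar A^{1/2}$. Now $\Ex_xA_x=I_r$, and so
$\norm{P_y}\le\tr P_y=\Ex_x\varphi(y[x])\le\mu$.

Take the matrices $G_x$ of Lemma~\ref{lem:gram}. By Markov's inequality, each
of the events $\tr A_x>2r$ and $\norm{G_x}^2>2\mu^2$ has probability less
than $1/2$. Fix a pointer $x$ for which neither occurs. Denote the
$r\times r$ blocks of $G_x$ by $G_x[\alpha,\alpha']$ and set
$\Omega_{\alpha\alpha'}=\tr(A_xG_x[\alpha,\alpha'])$. The matrix $\Omega$ is
positive semidefinite, and
$\norm\Omega\le\norm{A_x}\,\norm{G_x}\le2\sqrt2\,r\mu$.

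Averaging the factorization over the tables with $y[x]=z$ and using
\eqref{eq:gram}, we get
\[
 \varphi(z)=\sum_{\alpha,\alpha'}\Omega_{\alpha\alpha'}\,
 \lambda^{-|\alpha|-|\alpha'|}\chi_{\alpha+\alpha'}(z).
\]
Apply $\pE$. The terms with $|\alpha|,|\alpha'|\le D$ add up to the inner
product of two positive semidefinite matrices, which is nonnegative. By the
Cauchy--Schwarz inequality, the remaining terms add up to at least
$-\norm\Omega\sqrt\Sigma$, where
\begin{align*}
 \Sigma&=2\sum_{|\alpha|>D}\lambda^{-2|\alpha|}\sum_{\alpha'}\lambda^{-2|\alpha'|}
 \le2\cdot16^{-D}\Bigl(1+\frac{16|Z|}{\lambda^2}\Bigr)^{|V|}
       \Bigl(1+\frac{|Z|}{\lambda^2}\Bigr)^{|V|}\\
 &\le2\cdot16^{-D}\exp\bigl(17|Z||V|/\lambda^2\bigr)
 \le2\,(\mathrm e/16)^D\le2\cdot4^{-D}.
\end{align*}
Hence $-\pE\varphi\le4r\mu\,2^{-D}$.
\end{proof}

\section{Formulation complexity of $k$-dimensional matching}\label{sec:main}

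We can now state the main results. In both, $k$ is fixed and $n$ tends to
infinity.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is a $k_0$ such that for all $k\ge k_0$,
\[
 \fc\bigl(k,n,(1-\eps)k/4\bigr)=2^{\Theta(n)} .
\]
Consequently, the infimum of the gaps attained by formulations of size
$2^{o(n)}$ is $(1/4+o(1))k$ as $k\to\infty$. The same holds for
polynomial-size formulations, whether linear or semidefinite.
\end{theorem}

\begin{theorem}\label{thm:three}
There is an absolute constant $\delta>0$ such that
$\fc(k,n,1+\delta)=2^{\Theta(n)}$ for every $k\ge3$.
\end{theorem}

\subsection{Preparation for the proof: a hard family of instances}

Both theorems follow from the next proposition.

\begin{proposition}\label{prop:family}
For every $0<\eps<1$ and every sufficiently large $k$ there are $c>0$ and
integers $B,e_0$ with the following property. For every sufficiently large
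multiple $n$ of $e_0$, there is a hypergraph
$\mathcal H\subseteq\mathcal K_{k,n}$ with $B^2n$ hyperedges, together with
matchings $M_x\subseteq\mathcal H$ and subhypergraphs
$H_y\subseteq\mathcal H$, such that
\begin{enumerate}
\item[(i)] $\nu(H_y)\le s:=\dfrac{4n}{(1-\eps/2)k}$ for all $y$;
\item[(ii)] whenever $s\le\tau\le(1-\eps/2)n$, the matrix
$\bigl(\tau-|M_x\cap H_y|\bigr)_{x,y}$ has positive semidefinite rank at
least $\eps\,2^{cn-3}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:dummy}]
\end{proof}
\end{document}
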